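\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\cF{{\mathcal F}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cP{{\mathcal P}}
\newcommand\cS{{\mathcal S}}
\newcommand\be{{\mathbf e}}
\newcommand\bz{{\mathbf z}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Singular continuous spectrum at Coulomb decay]
{Singular continuous spectrum for potentials with Coulomb decay in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

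\begin{abstract}
In every dimension $d\ge2$ we construct smooth real potentials $V$, bounded by $A(1+|x|^2)^{-1/2}$, such that $-\Delta+V$ has singular continuous spectrum. The constant $A>0$ is arbitrary, and the singular continuous spectrum contains an interval of length proportional to $A^2$. The situation is therefore different from that of the half-line, where Kiselev [J.~Amer.\ Math.\ Soc.\ 18, 2005] proved that this decay excludes singular continuous spectrum. The proof splits embedded eigenvalues repeatedly, giving each new eigenfunction its own directions of oscillation at infinity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Let $V$ be a bounded real function on $\R^d$ that tends to zero at infinity. A basic question of scattering theory is how fast $V$ must decay in order that $-\Delta+V$ have no singular continuous spectrum. The short range condition $V=O(|x|^{-1-\varepsilon})$ is sufficient \cite{Agmon}. At the Coulomb rate $O(|x|^{-1})$, positive eigenvalues can appear \cite{NW}. By a theorem of Kato \cite{Kato}, they do not exceed $A^2$ if $|V|\le A/|x|$.

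On the half-line the question is settled. Singular continuous spectrum was found for sparse decaying potentials by Pearson \cite{Pearson} and for square integrable ones by Denisov \cite{Denisov}. Remling \cite{Remling} excluded it above the energy $4A^2/\pi^2$ when $|V|\le A/(1+x)$. Finally Kiselev \cite{Kiselev}, solving a problem of Simon \cite{Simon2000}, determined the exact borderline:
\begin{itemize}
\item[(a)] If $V=O(1/x)$, the singular continuous spectrum is empty.
\item[(b)] For every positive $h$ tending to infinity, there is a potential $V=O(h(x)/x)$ for which it is not empty.
\end{itemize}

Much less is known in higher dimension, see the survey \cite{DK}. The examples in (b) give radial potentials in $\R^3$ that decay slightly more slowly than $1/|x|$, while the proof of (a) uses ordinary differential equations. To our knowledge, it has remained open whether (a) holds for $d\ge2$. We show that it does not.

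\subsection{Main results}
Write $\sigma_{\rm sc}$ for the singular continuous spectrum.

\begin{theorem}\label{t:main}
Let $d\ge2$ and $A>0$. There exists a real $V\in C^\infty(\R^d)$ such that
\[
 |V(x)|\le \frac{A}{\sqrt{1+|x|^2}}\quad(x\in\R^d)
 \qquad\text{and}\qquad
 \sigma_{\rm sc}(-\Delta+V)\supset\Big[0,\Big(\frac{A}{13d}\Big)^2\Big].
\]
\end{theorem}

The general plan is the one of \cite{Kiselev}: an embedded eigenvalue is split into two nearby ones that share its spectral weight, and the repetition of this operation produces a Cantor measure. Each eigenvalue is sustained by a resonant oscillation of the potential, as in \cite{NW,Naboko,Simon1997}. Following Ionescu and Jerison \cite{IJ}, see also \cite{FS}, we use plane oscillations with anisotropic amplitudes. They can be concentrated in disjoint thin cones, so that their sum remains $O(1/|x|)$.

The difficulty is that all the eigenfunctions must be exact for one scalar potential, whereas a small change of the potential makes each of them radiate in every direction. We cancel this radiation by further small oscillations of the potential. When two energies are close, the cancellation is obstructed by their Wronskian, and we remove the obstruction by solving a divergence equation.

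Sections \ref{s:dir} and \ref{s:weights} introduce the frequencies and the weighted spaces. In Section \ref{s:main} we state the splitting theorem, deduce Theorem \ref{t:main} from it, and prove it. Section \ref{s:comp} compares the result with the one-dimensional theory. The divergence equation is treated in the Appendix.

\section{Directions and model eigenfunctions}\label{s:dir}

\subsection{Non-resonant directions}
Throughout the paper $r=\langle x\rangle=(1+|x|^2)^{1/2}$ and $\kappa=A/(13d)$. Let $\cK$ be the set of rational numbers in $(0,\kappa)$ with numerator and denominator prime to $3$. It is dense in $(0,\kappa)$, and $k\in\cK$ implies $3k\notin\cK$. Fix non-empty open subsets $O_a$, $a\ge1$, of the unit sphere such that the sets $O_a\cup(-O_a)$ are pairwise disjoint.

\begin{notation}
Let $I_j=\{2d(j-1)+1,\dots,2dj\}$. Given directions $\omega_a\in O_a$ and wave numbers $k_1,\dots,k_n\in\cK$, set
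\begin{gather*}
 p_a=k_j\omega_a,\qquad \varphi_a(x)=p_a\cdot x\qquad(a\in I_j),\\
 P_j=\{\pm p_a: a\in I_j\},\qquad P=P_1\cup\dots\cup P_n,\qquad
 S_j=\{\xi\in\R^d:|\xi|=k_j\}.
\end{gather*}
A \emph{reduced sum} is a vector $p+p'+p''$, where $p,p',p''\in P$ and no two of the three terms are opposite.
\end{notation}

\begin{lemma}\label{l:dir}
The directions $\omega_a\in O_a$ can be chosen so that any $d$ of them are linearly independent and so that, for all $n$ and all $k_1,\dots,k_n\in\cK$, distinct or not:
\begin{itemize}
\item[(i)] No reduced sum lies in $S_1\cup\dots\cup S_n$.
\item[(ii)] For every $\xi\in S_j\setminus P$ there are at least two indices $a\in I_j$ such that
\begin{equation}\label{e:good}
 \xi-p_a+p\notin S_i\qquad\text{for all $i\le n$ and all }p\in P_i\setminus\{p_a\}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Choose the $\omega_a$ independently and uniformly in $O_a$. Linear independence holds almost surely. Since $\cK$ is countable, it suffices to prove that (i) and (ii) hold almost surely for fixed wave numbers.

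(i) If $p=p'=p''$, the length of the sum is not in $\cK$. Otherwise one direction, say that of $p''$, occurs only once. Since $p+p'\ne0$, the equation $|p+p'+p''|=k_j$ confines this direction to an affine hyperplane.

(ii) Suppose that for some $\xi\in S_j\setminus P$, condition \eqref{e:good} fails for $2d-1$ indices $a\in I_j$. For each of them we have
\begin{equation}\label{e:bad}
 |\xi-p_a+p|=|p|\qquad\text{with some } p=\pm p_{b(a)}\ne p_a .
\end{equation}
Here $b(a)\ne a$, because $|\xi-2p_a|=k_j$ would force $\xi=p_a$. Among these indices we can select successively $a_1,\dots,a_d$ with $a_l\notin\{a_i,b(a_i):i<l\}$. Fix $\xi$ and all directions other than the $\omega_{a_l}$. Once $\omega_{a_1},\dots,\omega_{a_{l-1}}$ are given, equation \eqref{e:bad} confines $\omega_{a_l}$ to an affine hyperplane with normal $\xi+p\ne0$.

Let $D$ be the dimension of the manifold of all $(\omega_a)_{a\le2dn}$. For each of the finitely many choices of indices and signs, the pairs $(\xi,(\omega_a))$ just described form a semialgebraic set of dimension at most $(d-1)+D-d<D$. Its projection on the directions has measure zero.
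\end{proof}

\subsection{Configurations}
We fix such directions once and for all.

\begin{notation}
Set $s_a=\omega_a\cdot x$, $x_a^\perp=x-s_a\omega_a$, and
\[
 \rho_a=\big(1+s_a^2+M_a^2|x_a^\perp|^2\big)^{1/2},\qquad
 \psi_a=r|s_a|\,\rho_a^{-2},
\]
with constants $M_a\ge1$. We have $\psi_a\le|s_a|/\rho_a\le1$. We take $M_a$ so large that $\psi_a\le2^{-a}$ outside the cone over $O_a\cup(-O_a)$. Then
\begin{equation}\label{e:sum}
 \sum_{a\ge1}\psi_a\le2\quad\text{on }\R^d.
\end{equation}
\end{notation}

For $a\in I_j$ and smooth functions $c$, $\gamma$ we have
\begin{equation}\label{e:basic}
\begin{aligned}
 (\Delta+k_j^2)(c\cos\varphi_a)&=-2(p_a\cdot\nabla c)\sin\varphi_a+(\Delta c)\cos\varphi_a,\\
 \gamma\sin2\varphi_a\cdot c\cos\varphi_a&=\tfrac12\gamma c\sin\varphi_a+\tfrac12\gamma c\sin3\varphi_a .
\end{aligned}
\end{equation}
The terms in $\sin\varphi_a$ agree if $\gamma=-4p_a\cdot\nabla\log c$. This leads to the following class.

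\begin{definition}\label{d:conf}
A \emph{configuration} of size $N\ge0$ consists of a smooth real potential $V$, distinct numbers $k_1,\dots,k_N\in\cK$, and real functions $u_j\in H^2(\R^d)$ with $\|u_j\|_{L^2}=1$ and $(-\Delta+V)u_j=k_j^2u_j$, such that for some $\sigma\in(0,1]$ and $t_j>0$
\[
 V=\sum_{a\le 2dN}\gamma_a\sin2\varphi_a+O(r^{-1-\sigma}),\qquad
 u_j=y_j+O(r^{-d-\sigma}).
\]
Here
\[
 y_j=\sum_{a\in I_j}c_a\cos\varphi_a,\qquad
 c_a=t_j\rho_a^{-d},\qquad \gamma_a=-4p_a\cdot\nabla\log c_a\qquad(a\in I_j).
\]
\end{definition}

Since $\Delta(u_j-y_j)=O(r^{-d-\sigma})$, interior estimates give $\nabla(u_j-y_j)=O(r^{-d-\sigma})$ as well. The potential $V=0$ is a configuration of size $0$.

\section{Weighted spaces}\label{s:weights}

\subsection{Weights and symbols}
Let $d<q<\infty$.

\begin{notation}
A \emph{weight} is a positive function $w$ of $r$ such that
\[
 w(r)\le C\,w(r')\max\{r/r',r'/r\}^C .
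\]
We set
\[
 \|F\|_w=\|F/w\|_{L^q},\qquad \|F\|_w^*=\|F/w\|_{L^q}+\|F/w\|_{L^\infty}.
\]
A \emph{symbol of size $w$} is a smooth function $b$ with $|\partial^\alpha b|\le C_\alpha w\,r^{-|\alpha|}$ for all $\alpha$. When weights or symbols depend on parameters, these constants are required to be uniform.
\end{notation}

Every weight satisfies $w(x)\le C\langle x-x'\rangle^Cw(x')$. Hence, by the inequalities of Young and H\"older,
\begin{equation}\label{e:conv}
 \|\Theta*F\|^*_w\le C\|F\|_w
\end{equation}
for every kernel $\Theta$ that decreases rapidly at infinity and is $O(|x|^{1-d})$ at the origin. We shall use three consequences.

First, if the Fourier transform of $F$ is supported in a fixed compact set, then $\|\partial^\alpha F\|_w^*\le C_\alpha\|F\|_w$. Second, if it is supported at a fixed positive distance from $S_j$, then $F'=(\Delta+k_j^2)^{-1}F$, defined by a Fourier multiplier cut off near $S_j$, satisfies
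\begin{equation}\label{e:off}
 \|F'\|_w^*+\|\nabla F'\|_w^*\le C\|F\|_w .
\end{equation}
Third, let $\Theta$ be a Schwartz function with integral $1$ and $b$ a symbol of size $w'$. Then the mean value formula gives
\begin{equation}\label{e:comm}
 \|\Theta*(bF)-b\,(\Theta*F)\|_{ww'/r}\le C\|F\|_w,\qquad
 \|\Theta*F-F\|_w\le C\|\nabla F\|_w .
\end{equation}

\subsection{Solutions of polynomial growth}
The next lemma holds whether or not $k^2$ is an eigenvalue.

\begin{lemma}\label{l:Q}
Let $rV$ be bounded and let $k$ vary in a compact subset of $(0,\infty)$. There exist an integer $L\ge2$ and constants $C,\varepsilon_0>0$ with the following property. For $\|rv\|_{L^\infty}\le\varepsilon_0$ there is a linear map $Q_v:L^2\cap L^q\to W^{2,q}_{\rm loc}$, real if $V$ and $v$ are real, such that
\[
 (\Delta+k^2-V-v)Q_vf=f,\qquad
 |Q_vf|+|\nabla Q_vf|\le Cr^L\big(\|f\|_{L^2}+\|f\|_{L^q}\big).
\]
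The same bound holds for $Q_v-Q_{v'}$, with the additional factor $\|r(v-v')\|_{L^\infty}$.
\end{lemma}

\begin{proof}
We use the Carleman inequality \cite[Proposition 14.7.1]{Hormander}
\[
 2k\sqrt l\,\big\||x|^l\phi\big\|_{L^2}\le\big\||x|^{l+1}(\Delta+k^2)\phi\big\|_{L^2},
 \qquad l>0,\quad\phi\in C_c^\infty(\R^d\setminus\{0\}).
\]
For $l\ge1$, a cutoff at the origin extends it to $C_c^\infty(\R^d)$. For large $l$ it absorbs $V$. Using it with two different centers and setting $L=l+1$, we obtain
\[
 \|r^{L-1}\phi\|_{L^2}\le C\|r^L(\Delta+k^2-V)\phi\|_{L^2}.
\]
By duality, $\Delta+k^2-V$ has a bounded linear right inverse $Q_0:r^{L-1}L^2\to r^LL^2$. Set $Q_v=Q_0(1-vQ_0)^{-1}$, which is Lipschitz in $rv\in L^\infty$ near $0$. The pointwise bounds follow from interior $W^{2,q}$ estimates on unit balls. For the difference, one applies them to the equation
$(\Delta+k^2-V-v)(Q_v-Q_{v'})f=(v-v')Q_{v'}f$.
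\end{proof}

\section{Main result}\label{s:main}

\subsection{Statement}

\begin{theorem}\label{t:step}
Let a configuration $(V,k_j,u_j)$ of size $N$ and $\varepsilon>0$ be given, and put $n=N+1$. In each of the following two cases there is a sequence of configurations $(V',k_j,u_j')$ of size $n$, with the same $k_1,\dots,k_N$, along which $V'-V$ and each of its derivatives tend to $0$ uniformly, and
\begin{equation}\label{e:budget}
 r|V'-V|\le\varepsilon+6d\kappa\sum_{a\in I_n}\psi_a .
\end{equation}
\begin{itemize}
\item[(i)] \emph{Insertion.} The number $k_n\in\cK\setminus\{k_1,\dots,k_N\}$ is prescribed, and $u_j'\to u_j$ in $L^2$ for $j\le N$.
\item[(ii)] \emph{Splitting.} An index $m\le N$ is prescribed, $k_n\to k_m$, and $u_j'\to u_j$ in $L^2$ for $j\notin\{m,n\}$. Both $u_m'$ and $u_n'$ tend weakly to $u_m/\sqrt2$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}, assuming Theorem \ref{t:step}]
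Enumerate the open intervals $\Omega_1,\Omega_2,\dots$ with rational endpoints in $(0,\kappa^2)$. Start from $V_0=0$. At stage $l$, insert an eigenvalue in $\Omega_l$, call its eigenfunction $\phi_l$, and then split once, in turn, each of the eigenvalues present at that moment. Let $V_N$ be the potential of the configuration of size $N$. In passing from $V_N$ to $V_{N+1}$, take $\varepsilon=2^{-N-1}d\kappa$ and require $\|V_{N+1}-V_N\|_{C^N}\le2^{-N}$. Then $V_N$ converges uniformly to a smooth $V$. By \eqref{e:sum} and \eqref{e:budget},
\[
 r|V|\le d\kappa+12d\kappa=A.
\]

Label the descendants of the eigenvalue inserted at stage $l$ by finite binary words $\alpha$. We attach to each of them a compact interval $\Omega_{l,\alpha}\subset\Omega_l$ of length at most $4^{-|\alpha|}$ that contains it in its interior. We require that the intervals of two children be disjoint and contained in that of their parent. We also require that the eigenfunction $u$ currently labelled $(l,\alpha)$ satisfy
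\[
 |\langle\phi_l,u\rangle|^2>2^{-|\alpha|-1}.
\]
At each step these are finitely many strict conditions, and Theorem \ref{t:step} allows us to maintain them.

Fix $l$. Let $\mathfrak m_N$ and $\mathfrak m$ be the spectral measures of $\phi_l$ for $-\Delta+V_N$ and $-\Delta+V$. Then $\mathfrak m_N\to\mathfrak m$ weakly. Summing over descendants gives $\mathfrak m_N(\Omega_{l,\alpha})\ge2^{-|\alpha|-1}$ for large $N$. The interval being closed, the same bound holds for $\mathfrak m$. The Cantor set
\[
 \mathcal C=\bigcap_{i\ge0}\ \bigcup_{|\alpha|=i}\Omega_{l,\alpha}
\]
has Lebesgue measure zero, and $\mathfrak m(\mathcal C\cap\Omega_{l,\alpha})\ge2^{-|\alpha|-1}$ by continuity from above. Thus $\mathfrak m$ dominates one half of the uniform probability measure on $\mathcal C$, which has no atoms. The singular continuous part of $\mathfrak m$ therefore gives mass at least $\frac12$ to $\Omega_l$. So the closed set $\sigma_{\rm sc}(-\Delta+V)$ meets every $\Omega_l$, and it contains $[0,\kappa^2]$.
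\end{proof}

We now prove Theorem \ref{t:step}. We write the proof for splitting. Insertion is a simpler case of the same argument and is described at the end.

\subsection{Starting the proof}

\subsubsection{Parameters}
Let $\sigma$ be the exponent of the given configuration and $q=4d/\sigma$. Let $L$ be given by Lemma \ref{l:Q} for $V$ and for wave numbers near those under consideration. Set $K=L+d+2$.

The construction depends on an amplitude $t$ in a compact interval $T\subset(0,\infty)$, on a number $\Lambda\ge1$, and on a scale $R$. We choose $T$ first and $\Lambda$ next, and then let $R\to\infty$ through powers of $2$. All constants are independent of $R$ and $t$, and $o(1)$ is uniform in $t\in T$. For each $R$, choose $k_n\in\cK$ with
\[
 0<\tau:=k_n^2-k_m^2\le e^{-R}.
\]
Apply Lemma \ref{l:dir} with $k_n$ replaced by $k_m$. By continuity, there is $\delta>0$ such that, for large $R$, all reduced sums are at distance at least $3\delta$ from all spheres $S_j$.

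\subsubsection{The new amplitudes}
Choose a smooth function $\ell(s)\ge\max\{1,s\}$, equal to $1$ for $s\le\frac12$ and to $s$ for $s\ge2$, with $0\le s\ell'/\ell\le1$. Choose a smooth nondecreasing $\eta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[
 \ell_R(s)=R\,\ell(s/R),\qquad \Phi=\ell_R^{-3d/2}\,\ell_{R^2}^{d/2},\qquad
 \eta_R=\eta\big(\Lambda^{-1}\log(r/R)\big).
\]
Thus $\Phi(s)=R^{-d/2}$ for $s\le R/2$, $\Phi(s)=s^{-d}$ for $s\ge2R^2$, and $|s\Phi'/\Phi|\le3d/2$. For $a\in I_n$ define
\begin{gather*}
 h_a=\Big(\frac{\langle x_a^\perp\rangle}{\ell_R(\langle x_a^\perp\rangle)}\Big)^{2K},\qquad
 c_a=t\,\big(h_a+\eta_R(1-h_a)\big)\,\Phi(\rho_a),\\
 \gamma_a=-4p_a\cdot\nabla\log\Phi(\rho_a).
\end{gather*}
The factor $h_a$ makes the new function very small near the origin. It satisfies $p_a\cdot\nabla h_a=0$, so by \eqref{e:basic} it requires no potential of order $1/r$. We have
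\begin{equation}\label{e:gamma}
 r|\gamma_a|\le6d\kappa\,\psi_a .
\end{equation}
Set $y_n=\sum_{a\in I_n}c_a\cos\varphi_a$ and $y=(y_1,\dots,y_n)$, and introduce
\[
 w_j=r^{-d}\ \ (j\le N),\qquad w_n=\Phi(r)\min\{1,r/R\}^{2K},\qquad
 \nu_j=\tfrac12\sum_{a\in I_j}c_a^2 .
\]

For $a\in I_j$, the function $c_a$ is a symbol of size $w_j$, and $\gamma_a$ is a symbol of size $1/r$. To check this for $j=n$, note that $\langle x_a^\perp\rangle^{2K}$ is a polynomial and that $h_a$ only matters for $r\le e^\Lambda R$. Moreover $\langle x_a^\perp\rangle+\langle x_b^\perp\rangle\asymp r$ for $a\ne b$. Hence, with constants independent of $\Lambda$,
\begin{equation}\label{e:nondeg}
 c_a^2+c_b^2\asymp w_j^2\quad(a,b\in I_j,\ a\ne b),\qquad
 w_n\asymp w_m\quad\text{for }r\ge R^2 .
\end{equation}

The norm $\|w_n\|_{L^2}$ is bounded. The difference $y_n^2-\nu_n$ contains only nonzero frequencies, so its integral against a cutoff function at scale $R$ is $o(1)$. There is therefore $C_1\ge1$, independent of $\Lambda$ and $t$, such that for large $R$
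\begin{equation}\label{e:mass}
 t/C_1\le\|y_n\|_{L^2}\le C_1t .
\end{equation}
We take $T=[1/(2C_1),2C_1]$.

\subsubsection{The rotation and the approximate potential}
Let $\be_1,\dots,\be_n$ be the canonical basis of $\R^n$. Define $J\be_m=\be_n$, $J\be_n=-\be_m$, and $J\be_j=0$ otherwise. We seek the new eigenfunctions as the components of
\[
 U=e^{\vartheta J}Y,\qquad \vartheta=\tfrac\pi4(1-\eta_{R^2}),
\]
with $Y$ close to $(u_1,\dots,u_N,y_n)$. The two components $m,n$ are thus mixed in the region that carries their mass, and they are unmixed near infinity.

The variation of $\eta_R$ and $\vartheta$ produces, in component $j$, error terms $z_{j,a}\sin\varphi_a$ with
\[
\begin{aligned}
 z_{n,a}&=-2t(1-h_a)\Phi(\rho_a)\,p_a\cdot\nabla\eta_R &&(a\in I_n),\\
 z_{n,a}&=-2c_a\,p_a\cdot\nabla\vartheta &&(a\in I_m),\\
 z_{m,a}&=2c_a\,p_a\cdot\nabla\vartheta &&(a\in I_n),
\end{aligned}
\]
and $z_{j,a}=0$ otherwise. To cancel them we set
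\[
 \Gamma=\sum_{j,a}z_{j,a}\sin\varphi_a\,
 \frac{2\sum_{b\in I_j\setminus\{a\}}c_b\cos\varphi_b}{\sum_{b\in I_j\setminus\{a\}}c_b^2}\,.
\]
Let $a\ne b$. Up to terms whose frequencies are reduced sums, $\sin\varphi_a\cos\varphi_b\cos\varphi_{b'}$ equals $\frac12\sin\varphi_a$ if $b'=b$, and $0$ otherwise. This includes $b'=a$, where the product is $\frac12\sin2\varphi_a\cos\varphi_b$. Consequently
\begin{equation}\label{e:Gy}
 \Gamma y_j=\sum_az_{j,a}\sin\varphi_a+\text{terms whose frequencies are reduced sums}.
\end{equation}
By \eqref{e:nondeg}, $r|\Gamma|\le C/\Lambda$ with $C$ independent of $\Lambda$. We fix $\Lambda$ so that $r|\Gamma|\le\varepsilon/2$, and define
\[
 V^1=\sum_{a\in I_n}\gamma_a\sin2\varphi_a+\Gamma,\qquad
 V^0=\sum_{a\le2dN}\gamma_a\sin2\varphi_a+V^1,\qquad \widetilde V=V+V^1 .
\]
Then $\widetilde V-V^0=O(r^{-1-\sigma})$. For some $c_0>0$ we have $V^1=0$ and $\vartheta=\pi/4$ on $\{|x|\le2c_0R\}$. In particular $V^1$ and each of its derivatives are $O(1/R)$.

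With $E=\operatorname{diag}(k_1^2,\dots,k_n^2)$, let
\[
\begin{aligned}
 \cP&=e^{-\vartheta J}(\Delta+E-\widetilde V)e^{\vartheta J}\\
 &=\Delta+E-\widetilde V+2J\,\nabla\vartheta\cdot\nabla+(\Delta\vartheta)J+|\nabla\vartheta|^2J^2+D .
\end{aligned}
\]
The matrix $D=e^{-\vartheta J}Ee^{\vartheta J}-E$ is $O(e^{-R})$ and vanishes for $r\ge e^\Lambda R^2$. On its support all our weights lie between two powers of $R$, so its contribution to each estimate below is smaller than any power of $1/R$. On the support of $\nabla\vartheta$, the weights $w_m$ and $w_n$ are equivalent.

\subsubsection{The approximate eigenfunctions}
By \eqref{e:basic} and \eqref{e:Gy}, we can write
\[
\begin{aligned}
 V^1y_j&=\sum_az_{j,a}\sin\varphi_a+\sum_\zeta b_{j,\zeta}e^{i\zeta\cdot x}\qquad(j\le N),\\
 V^0y_n&=\sum_{a\in I_n}\tfrac12\gamma_ac_a\sin\varphi_a+\sum_az_{n,a}\sin\varphi_a+\sum_\zeta b_{n,\zeta}e^{i\zeta\cdot x}.
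\end{aligned}
\]
Here $\zeta$ runs over the reduced sums and $b_{j,\zeta}$ is a symbol of size $w_j/r$, which for $j\le N$ vanishes on $\{|x|\le2c_0R\}$. Define the real vector $\widetilde Y$ by
\[
 \widetilde Y=(u_1,\dots,u_N,y_n)+\sum_{j,\zeta}\frac{b_{j,\zeta}\,e^{i\zeta\cdot x}}{k_j^2-|\zeta|^2}\,\be_j .
\]
Then $\widetilde Y_j-y_j$ and its gradient are $O(r^{-\sigma}w_j)$. In $\cP\widetilde Y$, the terms of order $w_j/r$ cancel. For those containing $\sin\varphi_a$, this follows from \eqref{e:basic} and the definition of $z_{j,a}$. For the others it follows from the definition of $\widetilde Y$. Since the $u_j$ solve the equation with potential $V$ exactly, we obtain
\begin{equation}\label{e:res}
 \big|((\cP-D)\widetilde Y)_j\big|\le Cr^{-1-\sigma}w_j ,
\end{equation}
and for $j\le N$ the left-hand side vanishes on $\{|x|\le2c_0R\}$.

We measure errors in the space $\cF$ with norm
\[
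 \|f\|_\cF=\sum_{j=1}^n\|f_j\|_{\lambda w_j/r},\qquad
 \lambda=r^{-\sigma/2}\min\{1,r/\sqrt R\}^K .
\]
Let $g_0$ be equal to $(\cP\widetilde Y)_n$ for $r\le\sqrt R$ and to $0$ elsewhere. Since $r^{-\sigma/2}\in L^q$, estimate \eqref{e:res} gives
\begin{equation}\label{e:small}
 \|\cP\widetilde Y-g_0\be_n\|_\cF=o(1),\qquad
 \|g_0\|_{L^2}+\|g_0\|_{L^q}\le CR^{-K}.
\end{equation}

\subsection{The linearized equation}
Fix a nonnegative $\theta_0\in C_c^\infty(\{1<|x|<2\})$ with integral $1$, and let $\theta=R^{-d}\theta_0(x/R)$. For a vector function $W$, a scalar function $v$ and a number $\mu$, set
\[
 \cL(W,v,\mu)=\cP W-v\widetilde Y-\mu\,\theta\,\bz,\qquad \bz=\frac{y_m}{\nu_m}\,\be_n .
\]
The unknown $\mu$ is an auxiliary parameter, as in a Lyapunov--Schmidt reduction.

\begin{proposition}\label{p:lin}
For large $R$, the operator $\cL$ has a real linear right inverse $\cS:f\mapsto(W,v,\mu)$ on $\cF$, with $W\in W^{2,q}_{\rm loc}$, $v$ smooth, and
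\begin{equation}\label{e:bound}
 \sum_j\|W_j\|^*_{\lambda w_j}+\|v\|^*_{\lambda/r}\le C\|f\|_\cF,\qquad
 \|\partial^\alpha v\|_{L^\infty}\le C_\alpha\|f\|_\cF .
\end{equation}
For fixed $R$, it depends continuously on $t$ in the corresponding operator norms.
\end{proposition}

In the proof we allow complex functions and take real parts at the end. We say that a function $F$ depending linearly on $f$ is \emph{of order $w$} if $\|F\|_w\le C\|f\|_\cF$. A \emph{packet} of order $w$ with spectrum in a compact set $\Sigma$ is a finite sum of products $bF$, where $b$ is a symbol of some size $w'$, $F$ is of order $w/w'$, and the Fourier transform of $F$ is supported in $\Sigma$. By \eqref{e:conv}, such a packet and its derivatives are controlled in the norm $\|\cdot\|^*_w$. An \emph{envelope} is a packet with spectrum in $\{|\xi|\le2\delta\}$.

For vector functions depending linearly on $f$, we write $g\sim g'$ if
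\[
 g-g'=\cL(W,v,\mu)+e,
\]
where $(W,v,\mu)$ is linear in $f$ and satisfies \eqref{e:bound}, and where $e$ is \emph{negligible}. This means that $e_j$ is of order $(r^{-\sigma}+R^{-1})\lambda w_j/r$ for each $j$. Since $\widetilde Y_j-y_j=O(r^{-\sigma}w_j)$, we have
\begin{equation}\label{e:vy}
 v\,y\sim0\qquad\text{for every packet $v$ of order }\lambda/r .
\end{equation}

We first prove that $f\sim0$. Using a fixed partition of unity in frequency, we decompose $f_j$ into finitely many pieces of order $\lambda w_j/r$, with Fourier supports of four kinds:
\begin{itemize}
\item[I.] at positive distance from $S_j$;
\item[II.] in a compact ball $\Sigma$ on which \eqref{e:good} holds for two fixed indices of $I_j$;
\item[III.] within distance $\delta$ of a point of $P_j$;
\item[IV.] within distance $\delta$ of a point of $P_n$ if $j=m$, or of $P_m$ if $j=n$.
\end{itemize}
Such a partition exists for $k_n=k_m$ by Lemma \ref{l:dir}(ii) and compactness, with $\delta/2$ in place of $\delta$. It remains valid, with uniform margins, for large $R$. Parts I to IV treat these four kinds, and Part V removes the negligible error.

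\subsubsection*{\textbf{Part I}: Frequencies away from the sphere}
Let $bF$ be of order $\lambda w_j/r$, where $b$ is a symbol and the Fourier support of $F$ is at a fixed positive distance from $S_j$. Take
\[
 W=b\,\big((\Delta+k_j^2)^{-1}F\big)\,\be_j .
\]
By \eqref{e:off}, $W_j$ and $\nabla W_j$ are of order $\lambda w_j/r$. Every term of $\cP W-bF\be_j$ contains a derivative of $b$, a coefficient $O(1/r)$, or the matrix $D$. Hence $bF\be_j\sim0$.

This applies in particular to an envelope multiplied by $e^{i\zeta\cdot x}\be_j$, where $\zeta$ is a reduced sum. We discard such terms from now on.

\subsubsection*{\textbf{Part II}: Generic frequencies on the sphere}
Let $F$ be a piece of the second kind, with indices $a,b\in I_j$. By \eqref{e:nondeg},
\[
 v=\frac{2\,(c_ae^{-i\varphi_a}+c_be^{-i\varphi_b})}{c_a^2+c_b^2}\,F
\]
is a packet of order $\lambda/r$. Expand $v\,y$. The terms in which the phase $\varphi_a$ or $\varphi_b$ cancels add up to $F\be_j$. By \eqref{e:good}, every other term in component $i$ has its spectrum away from $S_i$. Part I and \eqref{e:vy} give $F\be_j\sim0$.

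\subsubsection*{\textbf{Part III}: Frequencies of the same eigenfunction}
Let $F$ be an envelope of order $\lambda w_j/r$, and let $p=\pm p_a$ with $a\in I_j$. With sums over $b\in I_j\setminus\{a\}$, take
\[
 v=\frac{2F}{\sum_bc_b^2}\sum_b\big(c_b\,e^{i(p-p_b)\cdot x}-c_a\,e^{-2i\varphi_b}\big).
\]
The only terms of $v\,y$ whose frequencies are not reduced sums are in component $j$. Their sum is
\[
 \frac{F}{\sum_bc_b^2}\sum_b\big(c_b^2e^{ip\cdot x}+c_bc_ae^{-i\varphi_b}-c_ac_be^{-i\varphi_b}\big)=Fe^{ip\cdot x}.
\]
Hence $Fe^{ip\cdot x}\be_j\sim0$.

\subsubsection*{\textbf{Part IV}: Frequencies of the other member of the pair}
Let first $p=\pm p_a$ with $a\in I_n$, and let $F$ be an envelope of order $\lambda w_m/r$. For $v=Fe^{ip\cdot x}y_m/\nu_m$ we find $v\,y\sim Fe^{ip\cdot x}\be_m+\frac12c_aF\bz$. Therefore
\[
 Fe^{ip\cdot x}\be_m\sim-\tfrac12c_aF\,\bz .
\]
Next let $p=\pm p_a$ with $a\in I_m$, and let $F$ be an envelope of order $\lambda w_n/r$. Put
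\[
 g=Fe^{ip\cdot x}-\tfrac12c_aF\,y_m/\nu_m,\qquad v=g\,y_n/\nu_n .
\]
The terms of frequency zero in $g\,y_m$ cancel, so that $v\,y\sim g\,\be_n$. Thus $Fe^{ip\cdot x}\be_n\sim\frac12c_aF\bz$, or equivalently
\begin{equation}\label{e:rule}
 F\cos\varphi_a\,\be_n\sim\tfrac12c_aF\,\bz,\qquad F\sin\varphi_a\,\be_n\sim0\qquad(a\in I_m).
\end{equation}

So far we have shown that $f\sim G\,\bz$, where $G$ is a packet with spectrum in $\{|\xi|\le\delta\}$, of order
\[
 w_*=\lambda w_mw_n/r .
\]
The function $G$ is the slowly oscillating part of $y_mf_n-y_nf_m$. This expression is the source term of the Wronskian, and it vanishes for $f=v\,y$. We must therefore remove $G\bz$ by means of $W$.

The weight $w_*$ grows at least like $r$ for $r\le R$ and decays at least like $r^{-d-1}$ for $r\ge R$. Lemma \ref{l:div} of the Appendix gives
\[
 G=\Div B+\tau\beta+\mu\theta,
\]
where $\nabla B$, $(\tau+1/r)B$, $\nabla\beta$, $(\tau+1/r)\beta$, $\tau^{-1}\nabla^2\beta$ and $\mu\theta$ are of order $w_*$. Convolve this identity with a Schwartz function $\Theta$ whose Fourier multiplier equals $1$ near $\{|\xi|\le\delta\}$ and vanishes for $|\xi|\ge2\delta$. By \eqref{e:comm}, this changes $G\bz$ and $\mu\theta\bz$ by negligible terms. Also $\mu\theta\bz\sim0$ by the definition of $\cL$. Replacing $B$ and $\beta$ by $\Theta*B$ and $\Theta*\beta$, we may thus assume that they are envelopes with the same bounds, and that
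\begin{equation}\label{e:G}
 f\sim(\Div B+\tau\beta)\,\bz .
\end{equation}

Write $B=\sum_aB_ap_a$, where $a$ runs over $d$ fixed indices of $I_m$. For these indices $c_a\asymp w_m$. Let
\[
 W^a=\frac{B_a}{c_a}\sin\varphi_a\,\be_n ,
\]
which satisfies \eqref{e:bound}. By \eqref{e:rule},
\[
\begin{aligned}
 (\Delta+E)W^a&=\Big(2p_a\cdot\nabla\frac{B_a}{c_a}\,\cos\varphi_a+\Big[(\Delta+\tau)\frac{B_a}{c_a}\Big]\sin\varphi_a\Big)\be_n\\
 &\sim \Big(c_a\,p_a\cdot\nabla\frac{B_a}{c_a}\Big)\bz .
\end{aligned}
\]
In $V^0W^a$, two sorts of terms have frequencies that are not reduced sums. Those coming from $\Gamma$ have frequencies in $P_n$, since each term of $\Gamma$ contains at most one index of $I_m$, the other one being in $I_n$. They are covered by Part III. The remaining term comes from $\sin2\varphi_a\sin\varphi_a=\frac12(\cos\varphi_a-\cos3\varphi_a)$. Hence
\[
 -V^0W^a\sim-\tfrac14\gamma_aB_a\,\bz=\frac{B_a}{c_a}\,(p_a\cdot\nabla c_a)\,\bz .
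\]
The term $2J\nabla\vartheta\cdot\nabla W^a$ lies in component $m$ and has frequencies in $P_m$, so Part III applies to it too. The other terms of $\cP W^a$ are negligible. Adding up, we find
\[
 \cP W^a\sim(p_a\cdot\nabla B_a)\,\bz,\qquad\text{whence}\qquad(\Div B)\,\bz\sim0 .
\]

Finally, take one index $a\in I_m$ and $W=2(\beta/c_a)\cos\varphi_a\,\be_n$. Then
\[
 (\Delta+E)W=\Big(\frac{2\tau\beta}{c_a}\cos\varphi_a-4p_a\cdot\nabla\frac\beta{c_a}\,\sin\varphi_a+2\Big[\Delta\frac\beta{c_a}\Big]\cos\varphi_a\Big)\be_n .
\]
The last term is negligible, by the bounds on $\beta$ and because $\tau\le1/R$. The contribution of $\gamma_a\sin2\varphi_a\,W$ at the frequencies $\pm p_a$ is a multiple of $\sin\varphi_a\,\be_n$. The other terms of $\cP W$ are treated as before. So \eqref{e:rule} gives $\cP W\sim\tau\beta\,\bz$, and $\tau\beta\,\bz\sim0$. In view of \eqref{e:G}, we have proved that $f\sim0$.

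\subsubsection*{\textbf{Part V}: The error in a bounded region}
We now have $f=\cL(W,v,\mu)+e$ with $e$ negligible. The restriction of $e$ to $\{|x|>R_1\}$ has norm at most $C(R_1^{-\sigma}+R^{-1})\|f\|_\cF$. Fix $R_1$, independent of $R$, so that this is at most $\frac14\|f\|_\cF$ for large $R$.

Let $e'$ be the restriction of $e$ to $\{|x|\le R_1\}$. Let $\chi\in C_c^\infty(\{|x|<2\})$ be equal to $1$ on the unit ball, and let $R_2>R_1$. Set
\[
 W_j'=\chi(x/R_2)\,Q_0e_j',
\]
with $Q_0$ from Lemma \ref{l:Q} for $k=k_j$. For large $R$, on $\{|x|\le2R_2\}$ we have $\cP=\Delta+E-V+D$, and $\lambda w_j$ is a multiple of a power of $r$ with exponent at least $K-d-\frac12=L+\frac32$. The multiplicative factor depends on $R$, but it cancels in the estimate of each component. Using $d/q\le\frac14$, we see that
\[
 \cP W'-e'=\sum_j[\Delta,\chi(\cdot/R_2)]Q_0e_j'\;\be_j+DW'
\]
has norm at most $(C(R_1)/R_2+o(1))\|f\|_\cF$. Fix $R_2$ so that this is at most $\frac14\|f\|_\cF$ for large $R$.

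The linear map $\cS_0f=(W+W',v,\mu)$ satisfies \eqref{e:bound}, and $\|1-\cL\cS_0\|\le\frac12$ on $\cF$. We take for $\cS$ the real part of $\cS_0(\cL\cS_0)^{-1}$. The parameter $t$ enters the construction only through symbols that depend smoothly on it, so $\cS$ is continuous in $t$. This proves Proposition \ref{p:lin}.\qed

\subsection{End of the proof}

\subsubsection{The nonlinear equation}
For a small real $f\in\cF$, let $(W,v,\mu)=\cS f$. With $\chi_R=\chi(x/(c_0R))$ and with $Q_v$ taken at $k=k_n$, define
\[
 Z=\chi_R\,(Q_vg_0)\,\be_n,\qquad Y=\widetilde Y+W-Z .
\]
On the support of $\chi_R$ we have $\cP=\Delta+E-V+D$, and therefore
\[
 (\cP-v)Z=g_0\be_n+\mathcal N(v),\qquad \mathcal N(v)=[\Delta,\chi_R]Q_vg_0\;\be_n+DZ .
\]
On the support of $\nabla\chi_R$ we have $\lambda w_n/r\asymp R^{-1-(d+\sigma)/2}$. By Lemma \ref{l:Q} and \eqref{e:small},
\[
 \|\mathcal N(v)\|_\cF+\|Z\|_{L^2}\le CR^{L+d/2+1-K}=o(1).
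\]
The Lipschitz constant of $f\mapsto\mathcal N(v)$ is $o(1)$ for the same reason. The equation
\begin{equation}\label{e:eq}
 (\cP-v)Y=\mu\,\theta\,\bz
\end{equation}
is equivalent to
\[
 f=vW+\mathcal N(v)-(\cP\widetilde Y-g_0\be_n).
\]
Since $\lambda\le1$, estimate \eqref{e:bound} shows that $f\mapsto vW$ is a bounded quadratic map on $\cF$, uniformly in $R$. By \eqref{e:small} and the contraction principle, there is a solution with $\|f\|_\cF=o(1)$. It depends continuously on $t\in T$.

Set $V'=\widetilde V+v$ and $U=e^{\vartheta J}Y$. Then $V'-V=V^1+v$ tends to zero uniformly with each derivative. Inequality \eqref{e:budget} follows for large $R$ from \eqref{e:gamma}, $r|\Gamma|\le\varepsilon/2$ and $\|rv\|_{L^\infty}=o(1)$.

For fixed $R$ and large $r$ we have $\vartheta=0$, $\Gamma=0$, $Z=0$, and $c_a=t\rho_a^{-d}$ for $a\in I_n$. Together with \eqref{e:bound}, this shows that $V'$ and $U_1,\dots,U_n$ have the asymptotic form required in Definition \ref{d:conf}, with $\sigma/2$ in place of $\sigma$. Equation \eqref{e:eq} reads
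\begin{equation}\label{e:U}
 (\Delta+E-V')U=\mu\,\theta\,e^{\vartheta J}\bz ,
\end{equation}
so $U\in H^2(\R^d)^n$.

\subsubsection{Choice of the amplitude}
We have $\|Y_j-u_j\|_{L^2}=o(1)$ for $j\le N$ and $\|Y_n-y_n\|_{L^2}=o(1)$. The $L^2$ norm of $Y$ on $\{r\ge R^2\}$ is also $o(1)$. Hence, in $L^2$,
\begin{equation}\label{e:mix}
 U_m=\frac{u_m-y_n}{\sqrt2}+o(1),\qquad U_n=\frac{u_m+y_n}{\sqrt2}+o(1),
\end{equation}
and $U_j=u_j+o(1)$ for the other indices. In particular
\[
 \langle U_m,U_n\rangle=\tfrac12\big(1-\|y_n\|_{L^2}^2\big)+o(1).
\]
By \eqref{e:mass}, this continuous function of $t$ has opposite signs at the ends of $T$. We choose $t$ so that it vanishes.

Now take the scalar product of \eqref{e:U} with $JU$. As $J$ is antisymmetric, the Laplacian and the potential drop out, and we get
\[
 \tau\langle U_m,U_n\rangle=\mu\int\theta\,\frac{Y_my_m}{\nu_m}\,dx .
\]
On the support of $\theta$ we have $Y_m=y_m+o(w_m)$, and $y_m^2-\nu_m$ contains only nonzero frequencies. The integral is therefore $1+o(1)$, and $\mu=0$. Thus the functions $u_j'=U_j/\|U_j\|_{L^2}$ are eigenfunctions of $-\Delta+V'$, and we have obtained a configuration of size $n$.

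For this choice of $t$ we have $\|y_n\|_{L^2}\to1$. Also $y_n\to0$ uniformly, hence weakly in $L^2$. By \eqref{e:mix}, $\|U_m\|_{L^2}$ and $\|U_n\|_{L^2}$ tend to $1$, and $u_m'$, $u_n'$ tend weakly to $u_m/\sqrt2$. This proves (ii).

\subsubsection{Insertion}
Here $k_n$ is fixed, and we take $t=1$, $J=0$, $\vartheta=0$ and $\mu=0$. Then $D=0$, and only the coefficients $z_{n,a}$ with $a\in I_n$ occur. Lemma \ref{l:dir} is applied directly to $k_1,\dots,k_n$. These numbers being distinct, $P\cap S_j=P_j$ for every $j$, so there are no pieces of the fourth kind and Part IV is omitted. The rest of the construction of $V'$ and $U$ is unchanged, and $U_n\ne0$ by \eqref{e:mass}. This proves (i) and finishes the proof of Theorem \ref{t:step}.\qed

\section{Comparison with the one-dimensional results}\label{s:comp}

On the half-line, the positive eigenvalues of a potential bounded by $A/(1+x)$ satisfy $\sum_jk_j^2\le A^2/2$, see \cite{KLS}. The oscillations that sustain different eigenvalues all act at the same points, so the constant $A$ must grow when their number increases at a fixed energy. This accounts for the factor $h$ in Kiselev's examples. For $d\ge2$ there are infinitely many disjoint cones, and inequality \eqref{e:sum} keeps the constant bounded.

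The dimension is used a second time in \eqref{e:nondeg}. An amplitude can grow like $|x_a^\perp|^{2K}$ while being constant along its direction of propagation, and two such amplitudes together dominate $|x|^{2K}$. Thus $K$ can be taken larger than the exponent $L$ of Lemma \ref{l:Q} without increasing the potential.

The singular continuous measures obtained here are limits of point measures carried by eigenvalues. By Kato's theorem, this method cannot reach energies above $A^2$. We have not tried to optimize the factor $(13d)^{-2}$ in Theorem \ref{t:main}.

\appendix
\section{A divergence equation with a small parameter}

We use Bogovski\u\i's theorem \cite{Bogovskii}: on a ball or a spherical shell $\Omega\subset\R^d$, $d\ge2$, the divergence has a bounded linear right inverse from the functions of $L^q(\Omega)$ with integral zero to $W^{1,q}_0(\Omega)^d$. The decomposition into pieces of integral zero used below is a standard device, see for example \cite{DRS}.

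\begin{lemma}\label{l:div}
Let $R=2^{l_0}\ge1$, $0<\tau\le1/(2R)$ and $\theta=R^{-d}\theta_0(x/R)$. Let $w$ be a weight such that
\[
\begin{aligned}
 w(r')&\le C(r'/r)\,w(r)&&\text{for }r'\le r\le R,\\
 w(r')&\le C(r/r')^{d+1}w(r)&&\text{for }R\le r\le r'.
\end{aligned}
\]
Then every $G$ with $\|G\|_w<\infty$ can be written as $G=\Div B+\tau\beta+\mu\theta$, where $B$, $\beta$ and the number $\mu$ are linear in $G$, and
\begin{multline*}
 \|\nabla B\|_w+\|(\tau+\tfrac1r)B\|_w+\|\nabla\beta\|_w+\|(\tau+\tfrac1r)\beta\|_w\\
 +\tau^{-1}\|\nabla^2\beta\|_w+\|\mu\theta\|_w\le C\|G\|_w .
\end{multline*}
The constant is independent of $R$ and $\tau$.
\end{lemma}

\begin{proof}
It suffices to treat separately the restrictions of $G$ to $\{|x|\le1/\tau\}$ and to its complement.

Assume first that $G$ is supported in $\{|x|\le1/\tau\}$. Let $G_0$ be its restriction to $\{|x|<2\}$, and $G_l$, $l\ge1$, its restriction to $\{2^l\le|x|<2^{l+1}\}$. Put $\theta_l=2^{-ld}\theta_0(2^{-l}x)$, $\mu_l=\int G_l$, $\mu=\sum_l\mu_l$, and
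\[
 a_l=\sum_{i\le l}\mu_i\quad(l<l_0),\qquad a_l=-\sum_{i>l}\mu_i\quad(l\ge l_0).
\]
Then
\[
 G-\mu\theta=\sum_{l\ge0}\big(G_l-\mu_l\theta_l+a_l(\theta_l-\theta_{l+1})\big).
\]
The $l$-th term has integral zero and is supported in the union of the regions $l$ and $l+1$. With $b_l=w(2^l)2^{ld(1-1/q)}$ we have
\[
 |\mu_l|\le Cb_l\|G_l\|_w,\qquad \|\theta_l\|_w\le C/b_l .
\]
Up to a constant, $b_l$ increases geometrically for $l\le l_0$ and decreases geometrically for $l\ge l_0$. Young's inequality for sequences therefore bounds $|\mu|/b_{l_0}$ and the $\ell^q$ norm of $(a_l/b_l)$ by $C\|G\|_w$. Apply Bogovski\u\i's theorem to each term after scaling, and add the solutions. We obtain $B$ with $\Div B=G-\mu\theta$ and $\|\nabla B\|_w+\|B/r\|_w\le C\|G\|_w$. On the support of $B$ we have $\tau\le C/r$. We take $\beta=0$.

Assume now that $G$ is supported in $\{|x|\ge1/\tau\}$. Cutting off the gradient of the fundamental solution of the Laplacian, we obtain a vector kernel $X$ supported in $\{|x|\le\frac12\}$ with $\Div X=\delta_0-\phi$, where $\delta_0$ is the Dirac mass and $\phi$ is smooth. Set $\mu=0$ and
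\[
 B=\tau^{d-1}X(\tau\,\cdot)*G,\qquad \beta=\tau^{d-1}\phi(\tau\,\cdot)*G .
\]
Then $G=\Div B+\tau\beta$, and $1/r\le2\tau$ on the supports of $B$ and $\beta$. In this region, $w$ varies by a bounded factor over distances of order $1/\tau$. The required bounds follow from Young's inequality and, for $\nabla B$, from the Calder\'on--Zygmund inequality, applied to the restrictions of $G$ to cubes of side $1/\tau$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agmon} S.~Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann.\ Scuola Norm.\ Sup.\ Pisa Cl.\ Sci.\ (4), 2 (1975), pp.~151--218.

\bibitem{Bogovskii} M.~E. Bogovski\u\i, \emph{Solution of the first boundary value problem for the equation of continuity of an incompressible medium}, Soviet Math.\ Dokl., 20 (1979), pp.~1094--1098.

\bibitem{Denisov} S.~A. Denisov, \emph{On the coexistence of absolutely continuous and singular continuous components of the spectral measure for some Sturm--Liouville operators with square summable potential}, J.\ Differential Equations, 191 (2003), pp.~90--104.

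\bibitem{DK} S.~A. Denisov and A.~Kiselev, \emph{Spectral properties of Schr\"odinger operators with decaying potentials}, in Proc.\ Sympos.\ Pure Math., vol.~76, Amer.\ Math.\ Soc., 2007. arXiv:math/0509668.

\bibitem{DRS} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka, and K.~Schumacher, \emph{A decomposition technique for John domains}, Ann.\ Acad.\ Sci.\ Fenn.\ Math., 35 (2010), pp.~87--114.

\bibitem{FS} R.~L. Frank and B.~Simon, \emph{Eigenvalue bounds for Schr\"odinger operators with complex potentials. II}, J.\ Spectr.\ Theory, 7 (2017), pp.~633--658.

\bibitem{Hormander} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators II}, Springer, 1983.

\bibitem{IJ} A.~D. Ionescu and D.~Jerison, \emph{On the absence of positive eigenvalues of Schr\"odinger operators with rough potentials}, Geom.\ Funct.\ Anal., 13 (2003), pp.~1029--1081.

\bibitem{Kato} T.~Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm.\ Pure Appl.\ Math., 12 (1959), pp.~403--425.

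\bibitem{Kiselev} A.~Kiselev, \emph{Imbedded singular continuous spectrum for Schr\"odinger operators}, J.\ Amer.\ Math.\ Soc., 18 (2005), pp.~571--603.

\bibitem{KLS} A.~Kiselev, Y.~Last, and B.~Simon, \emph{Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators}, Comm.\ Math.\ Phys., 194 (1998), pp.~1--45.

\bibitem{Naboko} S.~N. Naboko, \emph{Dense point spectra of Schr\"odinger and Dirac operators}, Theoret.\ and Math.\ Phys., 68 (1986), pp.~646--653.

\bibitem{NW} J.~von Neumann and E.~Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys.\ Z., 30 (1929), pp.~465--467.

\bibitem{Pearson} D.~B. Pearson, \emph{Singular continuous measures in scattering theory}, Comm.\ Math.\ Phys., 60 (1978), pp.~13--36.

\bibitem{Remling} C.~Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials}, Comm.\ Math.\ Phys., 193 (1998), pp.~151--170.

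\bibitem{Simon1997} B.~Simon, \emph{Some Schr\"odinger operators with dense point spectrum}, Proc.\ Amer.\ Math.\ Soc., 125 (1997), pp.~203--208.

\bibitem{Simon2000} B.~Simon, \emph{Schr\"odinger operators in the twenty-first century}, in Mathematical Physics 2000, Imperial College Press, 2000, pp.~283--288.

\end{thebibliography}
\end{document}
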